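\documentclass[a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\Jd}{Jd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Proper affine actions: the Hitchin case}
\author{Claude}
\date{Autonomous unpublished manuscript}
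\maketitle

\begin{abstract}
Let $\rho$ be a Hitchin representation of a closed surface group into $\PSL_n(\R)$, $\PSp_{2k}(\R)$, $\SO^+(k+1,k)$ or the split group $G_2$. We prove that $\Ad\circ\rho$ is the linear part of a properly discontinuous affine action on the Lie algebra if and only if $\rho$ is not Fuchsian. We control the Margulis invariants through a convexity property of length functions on the Hitchin component. Along the way we show that, for a suitable length function, every non-Fuchsian Hitchin representation strictly dominates a Fuchsian one. We also prove Tholozan's conjecture that every Hitchin representation dominates a self-dual one.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Margulis \cite{Mar83} discovered that a nonabelian free group can act properly discontinuously on $\R^3$ by affine transformations. Smilga \cite{Smi} extended the construction to a large class of representations of semisimple groups, which includes the adjoint representation of every noncompact one. He attaches to each regular affine map a vector, its \emph{Margulis invariant}, and shows that this vector is approximately additive under products. He then chooses the generators so that all the invariants stay close to one half-line, which forces properness.

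The generators of a closed surface group cannot be chosen independently. It is therefore much less clear which of its representations are linear parts of proper affine actions. The following results are known.
\begin{itemize}
\item A closed surface group of genus at least two has no proper affine action on $\R^3$ (Mess \cite{Mes07}; see also \cite{GM00}).
\item In any dimension, the linear part cannot be an irreducible Fuchsian representation (Labourie \cite{Lab01}; see also \cite{GLM09}).
\item Nor can it be a Hitchin representation acting on $\R^n$ in the standard way (Danciger and Zhang \cite{DZ19}; see also Labourie \cite{Lab22}).
\item Proper actions do exist. Danciger, Gu\'eritaud and Kassel \cite{DGK20} constructed the first ones, in particular on $\mathfrak{so}(3,1)$.
\item Bridgeman, Canary and Sambarino \cite{BCS26} recently obtained proper actions on $\mathfrak{sl}_2(\mathbb{C})$ for an explicit class of quasi-Fuchsian linear parts, with extensions to other complex groups.
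\end{itemize}
This leaves the question of Hitchin representations acting on the Lie algebra, which as far as we know was open. We answer it here, and the answer is the opposite of the one for the standard action.

The question turns out to be tied to a problem about lengths. Lee and Zhang \cite{LZ17} conjectured that the Hilbert length spectrum of a Hitchin representation is bounded below by that of a Fuchsian one. Tholozan \cite{Tho17} proved this for $n=3$ and reported Labourie's observation that it fails for $n\geq4$. He conjectured instead that the lower bound can be taken to be a Hitchin representation into $\PSp_{2k}(\R)$ or $\SO^+(k+1,k)$. We prove this conjecture as well.

\subsection{Basic notations}

We fix an integer $n\geq3$ and a closed oriented hyperbolic surface $S=\Gamma\backslash\mathbb{H}^2$. We write $\ell(\gamma)$ for the translation length of $\gamma\in\Gamma$, and $\ell_j(\gamma)$ for its length in another hyperbolic structure $j$. We use the following objects:
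\begin{itemize}
\item $\mathfrak{a}$, the space of traceless diagonal matrices, with the opposition involution $\vartheta(a_1,\dots,a_n)=(-a_n,\dots,-a_1)$ and the fundamental weights $\omega_k(a)=a_1+\dots+a_k$.
\item $\Jd(g)\in\mathfrak{a}$, the \emph{Jordan projection} of $g\in\PGL_n(\R)$. It lists, in nonincreasing order, the logarithms of the moduli of the eigenvalues of a representative of determinant $\pm1$.
\item $H=\diag(\frac{n-1}{2},\frac{n-3}{2},\dots,\frac{1-n}{2})$, and the linear form
\[\varphi(a):=\tr(aH)=\omega_1(a)+\dots+\omega_{n-1}(a).\]
Note that $\vartheta H=H$ and $\varphi\circ\vartheta=\varphi$.
\item $\iota:\PGL_2(\R)\to\PGL_n(\R)$, the action on binary forms of degree $n-1$, written in the basis $e_i=\binom{n-1}{i-1}X^{n-i}Y^{i-1}$.
\item $w=\iota\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, an antidiagonal matrix whose entries are alternately $1$ and $-1$.
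\item $\mathfrak{s}\subset\mathfrak{sl}_n(\R)$, the Lie algebra of the image of $\iota$, and $\pr:\mathfrak{sl}_n(\R)\to\mathfrak{s}$, the orthogonal projection for the trace form. It commutes with $\Ad\iota(\PGL_2(\R))$.
\end{itemize}
A representation of $\Gamma$ is \emph{Fuchsian} if it is conjugate to $\iota\circ j$, where $j$ is the holonomy of a hyperbolic structure. Its Jordan projections are then $\ell_j(\gamma)H$. A representation is \emph{Hitchin} if it can be continuously deformed into a Fuchsian one. We write $\Hit_n$ for the space of $\PGL_n(\R)$-conjugacy classes of Hitchin representations.

\subsection{Statement of main result}

Let $G\subset\PSL_n(\R)$ be one of the following groups: $\PSL_n(\R)$ itself, $\PSp_n(\R)$ for $n$ even, $\SO^+(k+1,k)$ for $n=2k+1$, or the split group $G_2$ for $n=7$. Let $\mathfrak{g}$ be its Lie algebra.

\begin{mainthm}
Let $\rho:\Gamma\to G$ be a Hitchin representation. Then $\Ad\circ\rho$ is the linear part of a properly discontinuous affine action of $\Gamma$ on $\mathfrak{g}$ if and only if $\rho$ is not Fuchsian.
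\end{mainthm}

The main step is the following inequality. For $n=3$ it is Tholozan's theorem.

\begin{theorem}\label{thm:dom}
Let $\rho\in\Hit_n$ be non-Fuchsian. Then there are a hyperbolic structure $j$ and a constant $K>1$ such that
\[\forall\gamma\in\Gamma,\quad \varphi\big(\Jd\rho(\gamma)\big)\;\geq\;K\,\varphi(H)\,\ell_j(\gamma).\]
\end{theorem}

So the conjecture of Lee and Zhang becomes true for every $n$ once the Hilbert length $\omega_1+\omega_{n-1}$ is replaced by $\varphi$. By the Cauchy--Schwarz inequality, the translation lengths of $\rho$ in the symmetric space are also at least $K$ times those of $\iota\circ j$.

For the Hilbert length itself we prove the following statement. Its case $i=1$ is Tholozan's conjecture.

\begin{theorem}\label{thm:selfdual}
For every $\rho\in\Hit_n$ there is a Hitchin representation $\rho'$, into $\PSp_n(\R)$ if $n$ is even and into $\SO^+(k+1,k)$ if $n=2k+1$, such that
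\[\forall\gamma\in\Gamma,\ \forall i,\quad(\omega_i+\omega_{n-i})\big(\Jd\rho'(\gamma)\big)\;\leq\;(\omega_i+\omega_{n-i})\big(\Jd\rho(\gamma)\big).\]
\end{theorem}

\begin{remark}
We make no claim about split groups of types $D$, $E$ and $F$.
\end{remark}

\subsection{Strategy of the proof}

Like Smilga, we obtain properness by confining the vector-valued Margulis invariants. We keep them in the half-space $\varphi>0$, at a distance from its boundary that grows with the length. In the adjoint representation, Margulis invariants are derivatives of Jordan projections. So we need a deformation of $\rho$ that uniformly increases all the $\varphi$-lengths. We find it in three steps.
\begin{itemize}
\item We put coordinates on $\Hit_n$ in which every function $\omega_k(\Jd\rho(\gamma))$ is convex.
\item In these coordinates, $\rho$ has a linear projection onto the Fuchsian locus. Along the segment from this projection to $\rho$, every $\varphi$-length has initial derivative zero, so it is nondecreasing. Comparing two coordinate systems makes the increase strict and uniform. This gives Theorem~\ref{thm:dom}.
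\item We join $\iota\circ j$ to $\rho$ by a segment, with $j$ as in Theorem~\ref{thm:dom}. By convexity, its final velocity is the required deformation.
\end{itemize}

Several ingredients come from earlier work. The coordinates are those of Bonahon and Dreyer \cite{BD14}, modified along closed leaves by the slithering maps of \cite{BD17}. The convexity comes from the positivity theorem of Fock and Goncharov \cite{FG06}, combined with Kingman's argument \cite{Kin61} for spectral radii of nonnegative matrices. For $n=2$ it is due to Bestvina, Bromberg, Fujiwara and Souto \cite{BBFS13}. Barman and Gupta \cite{BG} used the same positivity for a different domination problem, on punctured surfaces. The principle that uniformly lengthening or shortening deformations give proper actions goes back to \cite{GM00,GLM09} and underlies \cite{DGK20,BCS26}.

\subsection{Plan of the paper}

Section~\ref{sec:prelim} recalls limit curves and Margulis invariants. Section~\ref{sec:coord} sets up the coordinates. Section~\ref{sec:convex} proves the convexity, studies its equality case, and deduces Theorem~\ref{thm:selfdual}. Section~\ref{sec:fuchs} proves Theorem~\ref{thm:dom}, and Section~\ref{sec:main} proves the Main Theorem.

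\section{Preliminaries}\label{sec:prelim}

\subsection{Limit curves and frames}

We use the following results of Labourie \cite{Lab06} and of Fock and Goncharov \cite{FG06}. A Hitchin representation $\rho$ is discrete and faithful. For $\gamma\neq1$, the eigenvalues of $\rho(\gamma)$ are real and have distinct moduli. There is a continuous equivariant map $\xi$ from $\partial\mathbb{H}^2$ to the variety of full flags, which sends attracting fixed points to attracting flags and distinct points to transverse flags.

Moreover, the curve $\xi$ is \emph{positive}. In particular, take $x\neq y$ and a basis adapted to the pair $(\xi(x),\xi(y))$. For $z\notin\{x,y\}$, no coordinate of the line $\xi^1(z)$ vanishes. The sign patterns on the two arcs between $x$ and $y$ differ by changing every second sign.

Let $F^+$ and $F^-$ be the flags defined by $(e_1,\dots,e_n)$ and $(e_n,\dots,e_1)$. A co-oriented geodesic of $\mathbb{H}^2$ has a left endpoint $x$, a right endpoint $y$, and an arc of $\partial\mathbb{H}^2$ lying ahead of it.

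\begin{definition}
A \emph{frame} of this geodesic is an element $g\in\PGL_n(\R)$ such that $gF^+=\xi(x)$ and $gF^-=\xi(y)$, and such that $g^{-1}\xi^1(z)$ is spanned by a vector with positive coordinates for all $z$ ahead. The \emph{transition} from a frame $g$ to a frame $g'$, possibly of another geodesic, is $g^{-1}g'$.
\end{definition}

Two frames of the same co-oriented geodesic differ by right multiplication by an element of $\exp\mathfrak{a}$. If $g$ is a frame, then $gw$ is a frame for the opposite co-orientation.

\subsection{Margulis invariants}

An affine action on $\mathfrak{sl}_n(\R)$ with linear part $\Ad\circ\rho$ has the form
\[\gamma\cdot X=\Ad\rho(\gamma)X+u(\gamma),\]
where $u$ is a cocycle. For $\gamma\neq1$, let $P_1(\gamma),\dots,P_n(\gamma)$ be the spectral projections of $\rho(\gamma)$, ordered by decreasing modulus of the eigenvalues. Set $H_\gamma=\sum_i(\frac{n+1}{2}-i)P_i(\gamma)$.

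\begin{definition}
The \emph{Margulis invariant} of $\gamma$ is $M_u(\gamma):=\big(\tr(u(\gamma)P_i(\gamma))\big)_i\in\mathfrak{a}$.
\end{definition}

This is the invariant of \cite{Smi} for the adjoint representation. It satisfies
\begin{equation}\label{eq:phiM}
\varphi(M_u(\gamma))=\tr\big(u(\gamma)H_\gamma\big).
\end{equation}
If $\rho_t$ is a smooth path through $\rho$, then $u(\gamma)=\dot\rho(\gamma)\rho(\gamma)^{-1}$ is a cocycle. The perturbation formula for simple eigenvalues gives
\begin{equation}\label{eq:deriv}
M_u(\gamma)=\tfrac{d}{dt}\Jd\rho_t(\gamma).
\end{equation}

The following criterion is known (compare \cite[Section 6.3]{BCS26}). We include its short proof.

\begin{proposition}\label{prop:proper}
Suppose that $\varphi(M_u(\gamma))\geq c\,\ell(\gamma)$ for some $c>0$ and all $\gamma\neq1$. Then the affine action is properly discontinuous.
\end{proposition}

\begin{proof}
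Otherwise there are distinct elements $\gamma_m$ and bounded sequences $X_m,Y_m$ with $\gamma_m\cdot X_m=Y_m$. Fix $o\in\mathbb{H}^2$. After extraction, $\gamma_mo\to a$ and $\gamma_m^{-1}o\to b$ in $\partial\mathbb{H}^2$. We may replace $\gamma_m$ by $\gamma_mf$ and $X_m$ by $f^{-1}\cdot X_m$, for a fixed $f\in\Gamma$. So we may assume that $a\neq b$.

The fixed points of $\gamma_m$ then converge to $a$ and $b$, and $\ell(\gamma_m)\to\infty$. As $\xi(a)$ and $\xi(b)$ are transverse, the projections $P_i(\gamma_m)$ are bounded. They commute with $\rho(\gamma_m)$, and $u(\gamma_m)=Y_m-\Ad\rho(\gamma_m)X_m$. Hence
\[\tr\big(u(\gamma_m)P_i(\gamma_m)\big)=\tr\big((Y_m-X_m)P_i(\gamma_m)\big).\]
So $M_u(\gamma_m)$ is bounded, which contradicts the hypothesis.
\end{proof}

\section{Coordinates on the Hitchin component}\label{sec:coord}

In this section we write each $\rho(\gamma)$, up to conjugacy, as a product of matrices whose minors are sums of exponentials of the coordinates.

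Fix a pants decomposition $\mathcal{C}$ of $S$. Cut each pair of pants into two ideal triangles, along three geodesics that spiral towards its boundary. This gives a lamination whose \emph{closed leaves} are the curves of $\mathcal{C}$. Its other leaves are isolated. We use the same words for the lifts to $\mathbb{H}^2$.

\subsection{Triangles}

Let $T$ be a triangle. The logarithms of the triple ratios of its three flags form a vector $y_T\in\R^{(n-1)(n-2)/2}$. This vector determines the triple of flags up to $\PGL_n(\R)$, and it vanishes for Fuchsian representations.

Each side of $T$, co-oriented inwards, has a unique frame $g$ in which the line $\xi^1(z)$ at the opposite vertex is spanned by $(1,\dots,1)$. We call $g$ the \emph{entry frame} of that side and $gw$ its \emph{exit frame}. A \emph{turn matrix} is the transition from the entry frame of one side to the exit frame of another. It is a \emph{left turn} if their common vertex is the left endpoint, and a \emph{right turn} otherwise. If $R$ is a turn matrix, the reverse turn has matrix $w^{-1}R^{-1}w$.

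\begin{proposition}[{\cite[Section 9]{FG06}}]\label{prop:FG}
Each turn matrix depends only on $y_T$. Its representative of determinant $1$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item For a left turn it is upper triangular, with positive entries on and above the diagonal. For a right turn it is lower triangular, with positive entries on and below the diagonal.
\item Each minor is a finite linear combination, with nonnegative coefficients, of exponentials of linear forms in $y_T$.
\item Its diagonal part is $\exp\delta(y_T)$ for a linear map $\delta$ with values in $\mathfrak{a}$.
\item For $y_T=0$ it equals $\iota\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ or $\iota\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.
\end{enumerate}
\end{proposition}

We now adjust the frames slightly. Multiply the entry frame of the $i$-th side on the right by $\exp(a_iH)$, and keep the rule that the exit frame is the entry frame times $w$. For the two turns between sides $i$ and $i'$, this replaces $\delta$ by $\delta-(a_i+a_{i'})H$. These two turns have the same value of $\varphi\circ\delta$, because reversing a turn replaces $\delta$ by $\vartheta\delta$. The three sums $a_i+a_{i'}$ can be prescribed freely, so there is a unique choice of the $a_i$ for which
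\begin{equation}\label{eq:norm}
\varphi\circ\delta=0\quad\text{for all six turns.}
\end{equation}
The $a_i$ are linear in $y_T$, so Proposition~\ref{prop:FG} remains valid. \emph{From now on we use the adjusted frames.}

\subsection{Leaves}

Choose a co-orientation for each leaf in $S$. An isolated leaf $e$ carries the exit frame of the triangle behind it and the entry frame of the triangle ahead of it. The transition from the first to the second is $\exp(s_e)$ for some $s_e\in\mathfrak{a}$. For the opposite co-orientation it is $\exp(\vartheta s_e)$.

Now let $c$ be a closed leaf in $\mathbb{H}^2$. On each side of $c$, the nearby leaves belong to a \emph{fan}: a bi-infinite sequence of leaves that share one endpoint with $c$. Let $l_0,l_1,\dots$ be consecutive leaves of the fan behind $c$, converging to $c$ and co-oriented like $c$. Let $g_k$ be the entry frame that $l_k$ receives from the triangle ahead of it.

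The transition $g_0^{-1}g_k$ is a product of matrices $\exp(s_e)$ or $\exp(\vartheta s_e)$ and of turns, all in the same direction. So it is triangular, and we can write
\[g_0^{-1}g_k=U_k\exp(d_k),\qquad U_k\text{ unipotent},\quad d_k\in\mathfrak{a}.\]
The matrix $U_k$ is determined by the flag at the other endpoint of $l_k$. By continuity and transversality of $\xi$, it converges to a limit $U$, and $g^-:=g_0U$ is a frame of $c$.

The fan ahead of $c$ is treated symmetrically. With the analogous notation, write $(g'_k)^{-1}g'_0=\exp(d'_k)U'_k$. Then $U'_k$ converges to a limit $U'$, and $g^+:=g'_0(U')^{-1}$ is a frame of $c$. We call $U$ and $U'$ \emph{slithering matrices}, whatever the starting leaves and the co-orientation.

For each curve of $\mathcal{C}$ we fix one lift $c$ and the two starting leaves. We then define $s_c\in\mathfrak{a}$ by $(g^-)^{-1}g^+=\exp(s_c)$.

\subsection{The parametrization}

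Let $\mathcal{V}$ be the vector space of all tuples $p=((y_T),(s_e),(s_c))$, indexed by the triangles and leaves in $S$. We have associated a point of $\mathcal{V}$ to each Hitchin representation.

\begin{definition}
A linear map $\mathcal{V}\to\mathfrak{a}$ is \emph{admissible} if it is an integer linear combination of the maps $s_e$, $s_c$, $\delta$ and of their images under $\vartheta$.
\end{definition}

For example, the $d_k$ are admissible. The stabilizer of a closed leaf $c$ acts on each of its two fans by shifts. So each fan expresses $\Jd\rho(c)$ as an admissible function of $p$, not involving the coordinates of closed leaves.

Let $\mathcal{P}\subset\mathcal{V}$ be the set where, for every $c\in\mathcal{C}$, the two expressions agree and have strictly decreasing entries. It is a convex open subset of a linear subspace.

\begin{proposition}[Bonahon--Dreyer \cite{BD14}]\label{prop:BD}
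The coordinate map is a homeomorphism from $\Hit_n$ onto $\mathcal{P}$.
\end{proposition}

\begin{proof}
This is the main theorem of \cite{BD14}, up to a change of coordinates. For triangles and isolated leaves, the change is linear.

For a closed leaf, \cite{BD14} uses, in place of $g^\pm$, the frames of $c$ normalized by the line $\xi^1(z)$ at one vertex $z$ of each fan. The transition between such a frame and $g^\pm$ depends only on the configuration of flags of that fan, hence only on the $y_T$ and the $s_e$. So the two versions of $s_c$ differ by a continuous function of the $y_T$ and the $s_e$. Since the $s_c$ are unconstrained in $\mathcal{P}$, this change is a homeomorphism of $\mathcal{P}$.
\end{proof}

We write $\rho_p$ for the representation with coordinates $p$.

Let $\mathcal{E}$ be the class of functions on $\mathcal{P}$ given by a convergent series $\sum_mc_me^{f_m(p)}$, with $c_m\geq0$ and $f_m$ linear. This class is closed under sums and products. Such a series converges normally in a complex neighborhood of every point of $\mathcal{P}$, so its sum is analytic and can be differentiated term by term. By H\"older's inequality, every nonzero element of $\mathcal{E}$ has a convex logarithm.

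\begin{definition}
An \emph{elementary matrix} is one of the following matrix-valued functions on $\mathcal{P}$: a turn matrix, the exponential of an admissible map, or a slithering matrix. All of them are normalized to have determinant $1$.
\end{definition}

\begin{proposition}\label{prop:factor}
\begin{enumerate}[label=(\roman*)]
\item All minors of an elementary matrix lie in $\mathcal{E}$.
\item Suppose that an oriented geodesic crosses a triangle $T$ and later a triangle $T'$. Then the transition between the corresponding entry frames is a finite product of elementary matrices. We may require that any given finite set of intermediate triangles and isolated leaves contribute their own factors.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Only slithering matrices need an argument. We have $U_{k+1}=U_kN_k$, where $N_k$ is unipotent and triangular, and is a product of one turn matrix and exponentials of admissible maps. So each exterior power of $N_k$ is the identity plus a matrix whose entries are finite nonnegative combinations of exponentials. The minors of the $U_k$ are therefore partial sums of series of the required form. These series converge because $U_k\to U$. The case of $U'$ is symmetric.

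(ii) Between $T$ and $T'$, the geodesic crosses finitely many closed leaves. Near each of them it runs through a tail of each of the two fans, and we may take these tails as short as we like. Outside the tails it crosses finitely many triangles and leaves. These contribute turn matrices and factors $\exp(s_e)$ or $\exp(\vartheta s_e)$.

Changing the starting leaf of a fan multiplies $g^\pm$ by the exponential of an admissible map that involves no closed leaf. So two tails and the closed leaf between them contribute
\begin{equation}\label{eq:block}
U\exp(L)\,U',
\end{equation}
where $U$ and $U'$ are slithering matrices, and $L$ is $s_c$ or $\vartheta s_c$ plus an admissible function of the $y_T$ and the $s_e$.
\end{proof}

We record two consequences.
\begin{itemize}
\item Normalize $\rho_p$ so that the entry frame of one fixed side of one fixed triangle is the identity. Then each $\rho_p(\gamma)$ is a product of elementary matrices, their inverses, and copies of $w$. In particular it depends analytically on $p$.
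\item Suppose that $\gamma\neq1$ and that its axis is not a leaf. The axis then shares no endpoint with a leaf, since every endpoint of a leaf is an endpoint of a closed leaf. So it crosses some triangle $T$, and then $\gamma T$. Hence $\rho_p(\gamma)$ is conjugate to a product of elementary matrices, which we denote by $A_\gamma(p)$.
\end{itemize}

\section{Convexity of length functions}\label{sec:convex}

\subsection{Convexity}

\begin{proposition}\label{prop:convex}
For every $\gamma\in\Gamma$ and every $k$, the function $p\mapsto\omega_k(\Jd\rho_p(\gamma))$ is convex on $\mathcal{P}$.
\end{proposition}

\begin{proof}
If the axis of $\gamma$ is a leaf, the function is linear. Otherwise, by Proposition~\ref{prop:factor}, the matrix $\Lambda^kA_\gamma$ has entries in $\mathcal{E}$. So the sum $\Sigma_m$ of the entries of its $m$-th power lies in $\mathcal{E}$, and $\log\Sigma_m$ is convex. By Gelfand's formula, our function is the pointwise limit of $\frac1m\log\Sigma_m$.
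\end{proof}

This is already enough for Tholozan's conjecture.

\begin{proof}[Proof of Theorem~\ref{thm:selfdual}]
Let $\mathcal{D}$ be the set of $p\in\mathcal{P}$ such that $\rho'=\rho_p$ satisfies all the inequalities of the theorem. It contains the coordinates of $\rho$, and it is convex by Proposition~\ref{prop:convex}.

Passing to the contragredient representation is a continuous involution of $\Hit_n$. It replaces Jordan projections by their images under $\vartheta$, so it exchanges $\omega_i$ and $\omega_{n-i}$. Hence it preserves $\mathcal{D}$. By Smith's theorem \cite[Chapter III]{Bre72}, an involution of a contractible, finite-dimensional, metrizable space has a fixed point. So $\mathcal{D}$ contains a representation conjugate to its contragredient.

In Hitchin's parametrization by holomorphic differentials \cite{Hit92}, the involution changes the sign of the differentials of odd degree. Its fixed points are therefore exactly the Hitchin representations into $\PSp_n(\R)$ or $\SO^+(k+1,k)$.
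\end{proof}

\subsection{The equality case}

The next proof adapts the equality case of Kingman's theorem (see \cite{Nus86}) to a product of matrices.

\begin{proposition}\label{prop:equality}
Let $\gamma$ be a closed geodesic that crosses every curve of $\mathcal{C}$. Let $p_t=(1-t)p_0+tp_1$ be a segment in $\mathcal{P}$. If $t\mapsto\omega_1(\Jd\rho_{p_t}(\gamma))$ is affine on $[0,1]$, then $p_0=p_1$.
\end{proposition}

\begin{proof}
Every triangle and every isolated leaf of $S$ spirals towards some closed leaf, so $\gamma$ crosses all of them. Write
\[A(t):=A_\gamma(p_t)=R_1(t)\cdots R_N(t)\]
with elementary factors. We take the tails short enough that:
\begin{itemize}
\item every triangle of $S$ contributes a turn factor, and every fan that is crossed contributes one as well;
\item every isolated leaf of $S$ contributes a factor lying between two turn factors.
\end{itemize}
Both left and right turns occur, since the axis shares no endpoint with a leaf. All the factors are nonnegative and have positive diagonal. By Proposition~\ref{prop:FG}(i), $A(t)$ therefore has positive entries. Let $r(t)$ be its spectral radius. By hypothesis, $r(\frac12)=\sqrt{r(0)r(1)}$.

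For $t=0,1$, let $x^N(t)$ be a positive eigenvector of $A(t)$, and set $x^{i-1}(t)=R_i(t)x^i(t)$. Thus $x^0(t)=r(t)x^N(t)$. Let $z^i$ be the coordinatewise geometric mean of $x^i(0)$ and $x^i(1)$. The entries of $R_i$ are log-convex, so the Cauchy--Schwarz inequality gives, coordinate by coordinate,
\begin{equation}\label{eq:CS}
R_i(\tfrac12)\,z^i\leq z^{i-1}.
\end{equation}
It follows that $A(\frac12)z^N\leq r(\frac12)z^N$. Pairing with a positive left eigenvector of $A(\frac12)$ shows that this is an equality. Since the factors have positive diagonal, each inequality \eqref{eq:CS} is an equality too. The equality case of Cauchy--Schwarz, applied to each row, now yields
\begin{equation}\label{eq:gauge}
R_i(1)=D_{i-1}R_i(0)D_i^{-1},\qquad D_i:=\diag\big(x^i(1)/x^i(0)\big).
\end{equation}
Also, $D_0$ is a scalar multiple of $D_N$, so we may read the indices cyclically. We deduce that the coordinates agree, one type at a time.
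\begin{itemize}
\item \emph{Triangles.} Let $R_i$ be a left turn in $T$. The flags of $T$ are equivalent to the triple $(F^+,F^-,R_iF^-)$. For a right turn, replace the last flag by $R_iF^+$. By \eqref{eq:gauge}, the triples for $t=0$ and $t=1$ are equivalent. So $y_T$ is the same at $p_0$ and $p_1$, and $R_i(1)=R_i(0)$. Now \eqref{eq:gauge} and Proposition~\ref{prop:FG}(i) force $D_{i-1}$ and $D_i$ to be scalar.
\item \emph{Isolated leaves.} A diagonal factor between two turns has a scalar matrix $D_i$ on each side. As it has determinant $1$, it is the same for $t=0$ and $t=1$. So every $s_e$ is the same at $p_0$ and $p_1$.
\item \emph{Closed leaves.} We now know that $R_i(1)=R_i(0)$ for every factor, except possibly the middle factors in \eqref{eq:block}. For such an $i$, if one of $D_{i-1}$ and $D_i$ is scalar, so is the other. Starting from the nearest turn on each side, we find that both matrices adjacent to a middle factor are scalar. So $L(p_0)=L(p_1)$, and every $s_c$ is the same at $p_0$ and $p_1$. \qedhere
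\end{itemize}
\end{proof}

\section{Comparison with Fuchsian representations}\label{sec:fuchs}

In this section we prove Theorem~\ref{thm:dom}. We first project $\mathcal{P}$ onto the Fuchsian locus. We then show that $\varphi$-lengths are stationary along the fibers of the projection, at their Fuchsian points.

\subsection{The projection}

Let $\pi(a)=\varphi(a)H/\varphi(H)$ be the orthogonal projection of $\mathfrak{a}$ onto $\R H$. Define a linear map $\Pi:\mathcal{V}\to\mathcal{V}$ by replacing each $y_T$ by $0$, each $s_e$ by $\pi(s_e)$, and each $s_c$ by $\pi(s_c)$. By \eqref{eq:norm}, and since $\pi$ commutes with $\vartheta$, we have
\begin{equation}\label{eq:commute}
L\circ\Pi=\pi\circ L\quad\text{for every admissible }L.
\end{equation}

\begin{lemma}\label{lem:proj}
For every $p\in\mathcal{P}$, the point $\Pi p$ lies in $\mathcal{P}$, and $\rho_{\Pi p}$ is Fuchsian.
\end{lemma}

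\begin{proof}
The map $\pi$ sends a vector with strictly decreasing entries to a positive multiple of $H$. So \eqref{eq:commute} shows that $\Pi p$ satisfies the conditions defining $\mathcal{P}$.

At $\Pi p$, the turn matrices and the exponentials of admissible maps lie in the closed subgroup $\iota(\PGL_2(\R))$. So do the slithering matrices, which are limits of products of these. Hence $\rho_{\Pi p}$ takes its values in this subgroup. Being discrete and faithful, it is Fuchsian.
\end{proof}

\subsection{Stationarity}

Fix $p\in\mathcal{P}$, and set $p_t=\Pi p+t(p-\Pi p)$. This point lies in $\mathcal{P}$ for all $t$ in a neighborhood of $[0,1]$.

Call a differentiable path $R(t)$ in $\PGL_n(\R)$ \emph{stationary} if
\[R(0)\in\iota(\PGL_2(\R))\quad\text{and}\quad\pr\big(\dot R(0)R(0)^{-1}\big)=0.\]
Since $\pr$ is equivariant, products and inverses of stationary paths are stationary.

\begin{lemma}\label{lem:stationary}
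Every elementary matrix is stationary along $p_t$.
\end{lemma}

\begin{proof}
If $L$ is admissible, then $L(p_0)\in\R H$ and $\pi(L(p-\Pi p))=0$, by \eqref{eq:commute}. As $\pr$ coincides with $\pi$ on $\mathfrak{a}$, the path $\exp L(p_t)$ is stationary.

Next let $R_1,R_2,R_3$ be the three left turns of a triangle, in cyclic order. Going once around the triangle gives
\begin{equation}\label{eq:triangle}
(R_1w)(R_2w)(R_3w)=1.
\end{equation}
The matrix $\dot R_i(0)R_i(0)^{-1}$ is upper triangular, and by \eqref{eq:norm} its diagonal part is orthogonal to $H$. The projection $\pr$ commutes with $\operatorname{ad}H$. So it sends this matrix to $c_iE$ for some $c_i\in\R$, where $E$ spans the strictly upper triangular part of $\mathfrak{s}$.

All three matrices $R_i(0)w$ equal the same element $Q$. It is the image under $\iota$ of an element of order $3$ that permutes the vertices of an ideal triangle. Differentiating \eqref{eq:triangle} and applying $\pr$, we get
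\[c_1E+c_2\Ad(Q)E+c_3\Ad(Q^2)E=0.\]
These three nilpotent elements of $\mathfrak{s}\cong\mathfrak{sl}_2(\R)$ fix three distinct points of the projective line. So they are linearly independent, and all the $c_i$ vanish. Thus left turns are stationary. So are right turns, which have the form $w^{-1}R_i^{-1}w$.

Finally, each $U_k$ is a product of turn matrices and exponentials of admissible maps, so it is stationary. Its entries are partial sums of series that can be differentiated term by term. Hence the limit $U$ is stationary, and likewise $U'$.
\end{proof}

\begin{proposition}\label{prop:weak}
Let $\rho\in\Hit_n$, and let $\mathcal{C}$ be a pants decomposition. There is a hyperbolic structure $j_{\mathcal{C}}$ such that
\[\forall\gamma\in\Gamma,\quad\varphi(\Jd\rho(\gamma))\geq\varphi(H)\,\ell_{j_{\mathcal{C}}}(\gamma).\]
Moreover:
\begin{enumerate}[label=(\roman*)]
\item equality holds for the curves of $\mathcal{C}$;
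\item if $\rho$ is not Fuchsian, the inequality is strict for every $\gamma$ that crosses all the curves of $\mathcal{C}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\rho=\rho_p$ in the coordinates associated to $\mathcal{C}$. Define $j_{\mathcal{C}}$ by $\rho_{\Pi p}=\iota\circ j_{\mathcal{C}}$, and set $f(t)=\varphi(\Jd\rho_{p_t}(\gamma))$. We must compare $f(1)$ with $f(0)$.

If the axis of $\gamma$ is a leaf, then $f$ is constant by \eqref{eq:commute}. This proves (i).

Otherwise the path $A(t)=A_\gamma(p_t)$ is stationary, by Lemma~\ref{lem:stationary}. Since $A(0)\in\iota(\PGL_2(\R))$, the matrix $H_\gamma$ built from its spectral projections lies in $\mathfrak{s}$. By \eqref{eq:phiM} and \eqref{eq:deriv},
\[f'(0)=\tr\big(\dot A(0)A(0)^{-1}H_\gamma\big)=0.\]
As $f$ is convex, $f(1)\geq f(0)$.

Suppose that $f(1)=f(0)$. Then $f$ is constant on $[0,1]$. It is the sum of the convex functions $\omega_k(\Jd\rho_{p_t}(\gamma))$, so each of these is affine. If $\gamma$ crosses all the curves of $\mathcal{C}$, Proposition~\ref{prop:equality} gives $p=\Pi p$, and $\rho$ is Fuchsian. This proves (ii).
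\end{proof}

\subsection{Strict domination}

We use two facts about the Weil--Petersson metric on Teichm\"uller space.
\begin{itemize}
\item Any two points are joined by a geodesic $j(t)$, $t\in[0,1]$ (Wolpert \cite{Wol87}).
\item Suppose that this geodesic is nonconstant, and let $\gamma$ be any closed curve. By Wolf's formula \cite[Theorem 1.1]{Wolf12}, the second derivative of $\ell_{j(t)}(\gamma)$ is at least the integral, along the geodesic representative of $\gamma$, of a positive continuous function on $S$. This function depends continuously on $t$ and does not depend on $\gamma$.
\end{itemize}
By compactness there is then a constant $c>0$ such that
\begin{equation}\label{eq:WP}
\tfrac{d^2}{dt^2}\,\ell_{j(t)}(\gamma)\geq c\,\ell_{j(1/2)}(\gamma)\quad\text{for all }\gamma\in\Gamma\text{ and }t\in[0,1].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:dom}]
Choose a pants decomposition $\mathcal{C}$ and a simple closed geodesic $\gamma_0$ that crosses all its curves. Choose a second pants decomposition $\mathcal{C}'$ containing $\gamma_0$. By Proposition~\ref{prop:weak},
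\[\varphi(H)\,\ell_{j_{\mathcal{C}}}(\gamma_0)<\varphi(\Jd\rho(\gamma_0))=\varphi(H)\,\ell_{j_{\mathcal{C}'}}(\gamma_0).\]
So $j_{\mathcal{C}}\neq j_{\mathcal{C}'}$. Let $j$ be the midpoint of the Weil--Petersson geodesic joining them. By \eqref{eq:WP} and Proposition~\ref{prop:weak}, every $\gamma$ satisfies
\[\Big(1+\frac c8\Big)\ell_j(\gamma)\;\leq\;\frac{\ell_{j_{\mathcal{C}}}(\gamma)+\ell_{j_{\mathcal{C}'}}(\gamma)}{2}\;\leq\;\frac{\varphi(\Jd\rho(\gamma))}{\varphi(H)}.\qedhere\]
\end{proof}

\section{Construction of the action}\label{sec:main}

We first show that Fuchsian representations have to be excluded. For each irreducible summand of $\mathfrak{sl}_n(\R)$ this is Labourie's theorem \cite{Lab01}. To treat their sum, we combine the neutralized sections of \cite{GLM09} with the approximate additivity of Margulis invariants.

\begin{proposition}\label{prop:fuchsian}
If $\rho$ is Fuchsian, no affine action on $\mathfrak{sl}_n(\R)$ with linear part $\Ad\circ\rho$ is properly discontinuous.
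\end{proposition}

\begin{proof}
We may assume that $\Gamma\subset\PSL_2(\R)$ and that $\rho$ is the restriction of $\iota$. The geodesic flow on the compact manifold $\Gamma\backslash\PSL_2(\R)$ is right multiplication by a one-parameter subgroup $a_t$, with $\iota(a_t)=\exp(tH)$.

Using a partition of unity, choose a smooth map $\sigma:\PSL_2(\R)\to\mathfrak{sl}_n(\R)$ that is equivariant for the affine action. For a left-invariant vector field $X\in\mathfrak{s}$, the function
\[\eta_X(g):=\Ad\iota(g)^{-1}(X\sigma)(g)\]
is $\Gamma$-invariant. Decompose $\eta_H=\sum_mF_m$, where $\operatorname{ad}H$ acts on the values of $F_m$ by multiplication by $m$. Thus $F_0$ takes its values in $\mathfrak{a}$.

\begin{itemize}
\item \emph{The function $F_0$ has mean zero.} We have
\[X\eta_Y-Y\eta_X+[X,\eta_Y]-[Y,\eta_X]=\eta_{[X,Y]}.\]
Integrate against the Haar probability measure. The first two terms disappear, so the map sending $X$ to the mean of $\eta_X$ is a Lie algebra cocycle of $\mathfrak{s}$. By Whitehead's lemma it has the form $X\mapsto[X,Z]$. The matrix $[H,Z]$ has zero diagonal, which proves the claim.

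\item \emph{Only $F_0$ matters.} Set
\[\tau(g)=-\sum_{m>0}\int_0^\infty e^{-ms}F_m(ga_{-s})\,ds+\sum_{m<0}\int_0^\infty e^{ms}F_m(ga_s)\,ds.\]
The map $\tilde\sigma(g)=\sigma(g)+\Ad\iota(g)\tau(g)$ is continuous and equivariant. Differentiating along the flow shows that
\begin{equation}\label{eq:neutral}
\tilde\sigma(ga_t)=\tilde\sigma(g)+\Ad\iota(g)\int_0^tF_0(ga_s)\,ds.
\end{equation}

\item \emph{There are arbitrarily long closed orbits with bounded periods.} Here the \emph{period} of a closed orbit is the integral of $F_0$ over it, which is its Margulis invariant. Let $\psi$ be a linear form that is nonnegative on all periods. By \cite{LT05}, $\psi\circ F_0$ is cohomologous to a nonnegative continuous function. This function has mean zero, so it vanishes, and $\psi$ vanishes on all periods.

Therefore $0$ lies in the convex hull of the periods. So there are closed orbits $c_1,\dots,c_r$, with periods $v_1,\dots,v_r$, and numbers $b_i>0$ such that $\sum b_iv_i=0$. By specification \cite{Bow72}, for each $N$ there is a closed orbit that shadows each $c_i$ in turn for $\lfloor Nb_i\rfloor$ revolutions, with transitions of bounded duration. Shadowing is exponential and $F_0$ is smooth. So the period of this orbit is $\sum\lfloor Nb_i\rfloor v_i+O(1)$, which is bounded, while its length $t_N$ tends to infinity.
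\end{itemize}

These orbits give elements $\gamma_N\in\Gamma$ and points $g_N$ in a fixed compact set, with $\gamma_Ng_N=g_Na_{t_N}$. By \eqref{eq:neutral}, both $\tilde\sigma(g_N)$ and $\gamma_N\cdot\tilde\sigma(g_N)$ are bounded. Since $\ell(\gamma_N)=t_N\to\infty$, the action is not proper.
\end{proof}

\begin{proof}[Proof of Main Theorem]
The trace form gives a $G$-invariant decomposition $\mathfrak{sl}_n(\R)=\mathfrak{g}\oplus\mathfrak{g}^\perp$. A cocycle with values in $\mathfrak{g}$ defines affine actions on both $\mathfrak{g}$ and $\mathfrak{sl}_n(\R)$. The inclusion and the projection between these two spaces are equivariant, so one action is proper if and only if the other is. In particular, Proposition~\ref{prop:fuchsian} settles the Fuchsian case.

Now suppose that $\rho$ is not Fuchsian, and take $j$ and $K$ from Theorem~\ref{thm:dom}. In the coordinates associated to any pants decomposition, join $\iota\circ j$ to $\rho$ by a segment. This gives an analytic path $\rho_t$, which we conjugate so that $\rho_1=\rho$. Let $u$ be its tangent cocycle at $t=1$.

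For $\gamma\neq1$, the function $f(t)=\varphi(\Jd\rho_t(\gamma))$ is convex by Proposition~\ref{prop:convex}. Using \eqref{eq:deriv}, we obtain
\begin{equation}\label{eq:final}
\varphi(M_u(\gamma))=f'(1)\;\geq\;f(1)-f(0)\;\geq\;(K-1)\,\varphi(H)\,\ell_j(\gamma).
\end{equation}

Let $u_{\mathfrak{g}}$ be the component of $u$ in $\mathfrak{g}$. It is again a cocycle. We claim that $H_\gamma\in\mathfrak{g}$. Indeed, $\rho(\gamma)$ lies in a maximal split torus of $G$. For each of our groups, the weights of $\R^n$ form a single chain whose consecutive differences are simple roots. So $H_\gamma$ is the element of the Lie algebra of this torus on which every simple root takes the value $1$, for the order defined by $\rho(\gamma)$.

By \eqref{eq:phiM}, it follows that $\varphi(M_{u_{\mathfrak{g}}}(\gamma))=\varphi(M_u(\gamma))$. The ratio $\ell_j/\ell$ is bounded below by a positive constant, so \eqref{eq:final} gives the hypothesis of Proposition~\ref{prop:proper} for $u_{\mathfrak{g}}$. Hence the affine action
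\[\gamma\cdot X=\Ad\rho(\gamma)X+u_{\mathfrak{g}}(\gamma)\]
is properly discontinuous on $\mathfrak{g}$.
\end{proof}

\end{document}
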